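\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\PP}{\mathbf P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\ff}{\mathbf f}
\newcommand{\eps}{\varepsilon}
\newcommand{\Supp}{\operatorname{Supp}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\codim}{\operatorname{codim}}
\newcommand{\Vol}{\operatorname{Vol}}
\newcommand{\dist}{\operatorname{dist}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
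\numberwithin{equation}{section}

\title[Exceptional sets for compositions of endomorphisms]
{Algebraicity of exceptional sets for arbitrary compositions of endomorphisms of projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every sequence $f_1,f_2,\ldots$ of non-invertible endomorphisms of $\PP^k$, the preimages of a point under $f_1\circ\cdots\circ f_n$ equidistribute unless the point lies in a proper algebraic subset. No compactness, degree bound or randomness is assumed. For bounded sequences, we determine exactly which points and which positive closed $(1,1)$-currents equidistribute.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $\PP^k$ be complex projective space, with its Fubini--Study form $\omega$ of mass one.
A \emph{tower} is a sequence $\ff=(f_n)_{n\geq1}$ of holomorphic endomorphisms of $\PP^k$ of algebraic degrees $d_n\geq2$.
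We put
\[
 F_n:=f_1\circ\cdots\circ f_n,\qquad D_n:=d_1\cdots d_n.
\]
The tower is \emph{bounded} if all $f_n$ lie in a compact set of endomorphisms; the degrees $d_n$ are then bounded.
We say that a point $a\in\PP^k$ \emph{equidistributes} if
\begin{equation}\label{eq:equi}
 D_n^{-k}F_n^*(\delta_a-\omega^k)\longrightarrow0\quad\text{weakly}.
\end{equation}

Russakovskii and Shiffman showed that \eqref{eq:equi} holds outside a pluripolar set \cite[Theorem~1.1]{RS}.
For the iterates of one map, they asked whether the exceptional set is algebraic \cite[Section~2]{RS}.
We study the non-autonomous form of this problem.

\begin{question}\label{q:main}
Let $\ff$ be a tower. Do all points outside a proper algebraic subset of $\PP^k$ equidistribute?
\end{question}

For constant towers, the answer is affirmative by \cite{Brolin,FLM,Lyubich} when $k=1$, and by \cite{BD,DS03} in every dimension; see \cite[Section~1.4]{DS10}, where the limits at exceptional points are also described.
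There the exceptional set is the largest totally invariant proper algebraic subset.
For varying maps in higher dimension, Forn\ae ss and Weickert \cite{FW} obtained convergence after averaging over random perturbations of one map.
Peters \cite[Proposition~7]{Peters} treated individual bounded sequences, for points outside sets of small measure.
As far as we know, Question~\ref{q:main} has remained open for $k\geq2$, even for sequences taking only two values.

The exceptional set of a tower need not be totally invariant in any sense, so we describe it by multiplicities.
A \emph{chain} is a sequence $W=(W_n)_{n\geq0}$ of irreducible subvarieties of $\PP^k$ with $f_n(W_n)=W_{n-1}$.
Its terms have a common dimension $\dim W$.
We call it \emph{persistent} if
\[
 \limsup_{n\to\infty}\frac{e_{F_n}(W_n)}{D_n^{\codim W}}>0,
\]
where $e_{F_n}(W_n)$ is the local degree of $F_n$ at a general point of $W_n$.
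The \emph{trivial} chain $W_n=\PP^k$ is persistent.
Let $\mu_{n,W}$ be the probability measure proportional to $(F_n^*\omega)^{\dim W}\wedge[W_n]$, and set
\[
 E(\ff):=\bigcup_{W\text{ nontrivial and persistent}}W_0 .
\]

The main theorem describes the preimages of every point under every tower.

\begin{theorem}\label{thm:main}
There is a constant $N(k)$, depending only on $k$, such that the following hold for every tower $\ff$.
\begin{enumerate}
\item There are at most $N(k)$ persistent chains, and the sum of $\deg W_n$ over these chains is at most $N(k)$ for all large $n$. In particular, $E(\ff)$ is a proper algebraic subset of $\PP^k$.
\item For every $a\in\PP^k$ there are numbers $c_W(a)\geq0$ of sum one, indexed by the persistent chains with $a\in W_0$, such that
\[
 D_n^{-k}F_n^*\delta_a-\sum_Wc_W(a)\,\mu_{n,W}\longrightarrow0\quad\text{weakly}.
\]
\item A point $a$ lies outside $E(\ff)$ if and only if $D_n^{-k}(F_n^*\delta_a)(V_n)\to0$ for every sequence of hypersurfaces $V_n$ of bounded degree.
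\end{enumerate}
\end{theorem}

This answers Question~\ref{q:main}.

\begin{corollary}\label{cor:main}
For every tower $\ff$, all points outside $E(\ff)$ equidistribute. Moreover:
\begin{enumerate}
\item if $\ff$ is bounded, then no point of $E(\ff)$ equidistributes;
\item if $\ff$ is a stationary random sequence, then almost surely every persistent chain satisfies $f_n^{-1}(W_{n-1})=W_n$ and $\deg W_{n-1}\leq N(k)$ for all $n\geq1$.
\end{enumerate}
\end{corollary}

No integrability condition is needed in (2).
In Theorem~\ref{thm:forward} we also obtain an equidistribution criterion for bounded sequences composed in the opposite order.

Here is a sketch of the proof of Theorem~\ref{thm:main}.
Fix a subvariety $Y$ and a finite linear projection $\pi\colon Y\to\PP^s$.
We push the ramification divisors of the normalized components of $F_n^{-1}(Y)$ forward to $\PP^s$, weighting each component by its multiplicity divided by $D_n^k$.
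The resulting $\Q$-divisors increase with $n$.
By Proposition~\ref{prop:RH}, their degrees are at most $(k+1)(\deg Y)^k$, even when $Y$ lies in the branch locus.
Their multiplicities are therefore small outside a hypersurface of bounded degree.
Over a point of small multiplicity, the fiber of $F_n$ is distributed almost like a general fiber over $Y$; see Lemmas~\ref{lem:algtest} and~\ref{lem:smoothtest}.

Repeating this on the remaining hypersurface of $Y$ gives a stratification of $\PP^k$ on whose strata the distribution of preimages is constant up to $\eps$.
Its total degree depends only on $k$ and $\eps$; see Proposition~\ref{prop:strat}.
This uniformity takes the place of invariance, since the same bound holds for every shifted tower $(f_{l+1},f_{l+2},\ldots)$.
Every persistent chain eventually consists of strata, which proves finiteness.
The remaining assertions follow by descending induction on dimension.

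For $Y=\PP^k$ and a constant tower, these divisors are the partial sums of the ramification series of Yoshikawa \cite[Sections~3 and~4]{Yoshikawa}.
Lelong numbers of such postcritical series are used to count inverse branches in \cite{DS03,DS10,DNT}.
Inverse branches over discs go back to Lyubich \cite{Lyubich} and Briend--Duval \cite{BD}, and the gradient estimate in Lemma~\ref{lem:smoothtest} follows Dinh--Sibony \cite{DS06}.

Our second theorem concerns divisors and, more generally, positive closed $(1,1)$-currents.
For constant towers, the case $k=2$ is due to Favre--Jonsson \cite{FJ03,FJ07}, and sufficient conditions in higher dimension are given in \cite{FS,Guedj,DS08,Parra}.
We call a nontrivial chain \emph{conical} if
\[
 \limsup_{n\to\infty}\frac{\ord_{W_n}(F_n^*\mathcal I_{W_0})}{D_n}>0,
\]
where $\mathcal I_{W_0}$ is the ideal sheaf of $W_0$, and the order is taken at the generic point of $W_n$.
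Conical chains are persistent by Lemma~\ref{lem:conical}, so there are at most $N(k)$ of them.

\begin{theorem}\label{thm:currents}
Let $\ff$ be a bounded tower and let $S$ be a positive closed $(1,1)$-current of mass one on $\PP^k$. Then
\[
 D_n^{-1}F_n^*(S-\omega)\longrightarrow0
\]
if and only if the generic Lelong number of $S$ along $W_0$ vanishes for every conical chain $W$.
\end{theorem}

We do not treat rates of convergence or cycles of intermediate codimension.
For the iterates of one map, both are the subject of the recent work \cite{LYY}.

\section{Notation and conventions}\label{sec:notation}

\begin{itemize}
\item A \emph{subvariety} is an irreducible closed algebraic subset of $\PP^k$.
The \emph{total degree} of an algebraic set, or of a finite family of subvarieties, is the sum of the degrees of its components or members.
A subvariety of degree at most $q$ is the common zero set of forms of degree $q$.

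\item The \emph{degree} of an endomorphism $g$ is its algebraic degree $d$.
The map $g$ is finite and flat of topological degree $d^k$.
Writing $m_g(x)$ for its local degree, put
\[
 P_g\varphi(b):=d^{-k}\sum_{g(x)=b}m_g(x)\varphi(x),\qquad
 \langle\Lambda_g\lambda,\varphi\rangle:=\langle\lambda,P_g\varphi\rangle .
\]
Thus $\Lambda_g=d^{-k}g^*$ on measures, and $\Lambda_{g\circ g'}=\Lambda_{g'}\Lambda_g$.
The operator $P_g$ preserves continuity, and hence also upper semicontinuity.

\item Let $Y$ be a subvariety of dimension $s$.
Every component $Y_i$ of $g^{-1}(Y)$ maps onto $Y$.
Its multiplicity $e_g(Y_i)$ in the cycle $g^*[Y]$ equals $m_g(x)$ for general $x\in Y_i$.
Its \emph{weight} is
\begin{equation}\label{eq:weight}
 w_g(Y_i):=\frac{e_g(Y_i)\deg(g|_{Y_i})}{d^k}
 =\frac{e_g(Y_i)}{d^{k-s}}\cdot\frac{\deg Y_i}{\deg Y}.
\end{equation}
The weights of the $Y_i$ add up to one.
Both $e_g$ and $w_g$ are multiplicative under composition.

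\item A probability measure on $Y$ is \emph{diffuse on $Y$} if it gives no mass to proper algebraic subsets of $Y$.
An example is $\lambda_Y:=\omega^s\wedge[Y]/\deg Y$, which is the Dirac mass when $Y$ is a point.
If $\lambda$ is diffuse on $Y$, then
\begin{equation}\label{eq:diffuse}
 \Lambda_g\lambda=\sum_iw_g(Y_i)\lambda_i,
\end{equation}
where $\lambda_i$ is the normalized pullback of $\lambda$ by $g|_{Y_i}$. It is diffuse on $Y_i$.

\item For a tower and $m\leq n$, put $F_{m,n}:=f_{m+1}\circ\cdots\circ f_n$, $D_{m,n}:=D_n/D_m$, and $\Lambda_{m,n}:=\Lambda_{F_{m,n}}$.

\item A \emph{test function} is a real $C^1$ function $\varphi$ on $\PP^k$ with $|\varphi|\leq1$ and $|d\varphi|\leq1$.

\item Let $B$ be an effective $\Q$-divisor on $\PP^s$.
If $\Delta$ is a disc in a line not contained in $\Supp B$, then $I(B,\Delta)$ is the sum of the local intersection numbers of $B$ with the line at the points of $\Delta$.
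In an affine chart, $L(B,c,r)$ denotes the average of $I(B,\Delta)$ over all linear discs of center $c$ and radius $r$, the direction being uniformly distributed.
By Crofton's formula, this is Lelong's ratio: a constant multiple of the mass of $B$ in the ball $\mathbb B(c,r)$ divided by $r^{2s-2}$.
It is additive in $B$, is at most $\deg B$, and decreases to $\mult_cB$ as $r\to0$.

\item We use $dd^c=(i/\pi)\partial\bar\partial$, and $\Vol$ is the measure $\omega^k$.
For a form $h$ of degree $q$, we regard $|h|$ as the function $|h(z)|/\|z\|^q$ on $\PP^k$.
\end{itemize}

\section{Ramification series along a subvariety}\label{sec:ramification}

We attach a branch divisor to an endomorphism and a subvariety.
Its degree is bounded independently of the endomorphism, and it controls the number of inverse branches over a disc.

\begin{notation}\label{not:Y}
Fix a subvariety $Y$ of dimension $s\geq1$ and degree $\kappa$, and a linear projection $\pi\colon Y\to\PP^s$ whose center misses $Y$.
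For $Y=\PP^k$ we take $\pi=\mathrm{id}$.
Let $Y^\circ$ be the set of smooth points of $Y$ at which $\pi$ is \'etale.

Let $g$ be an endomorphism of degree $d$.
Write $Y_i$ for the components of $g^{-1}(Y)$, put $e_i:=e_g(Y_i)$, and let $\iota_i\colon\widetilde Y_i\to Y_i$ be the normalization.
Let $R_i$ be the ramification divisor of the finite morphism
\[
 h_i:=\pi\circ g\circ\iota_i\colon\widetilde Y_i\to\PP^s,
\]
and define
\[
 B_Y(g):=d^{-k}\sum_ie_i\,h_{i*}R_i .
\]
\end{notation}

We will repeatedly use the following consequence of \eqref{eq:weight}:
\begin{equation}\label{eq:degsum}
 d^{-k}\sum_ie_i\,d^{s-1}\deg Y_i=\kappa/d.
\end{equation}

\subsection{A weighted Riemann--Hurwitz inequality}

\begin{proposition}\label{prop:RH}
For all endomorphisms $g$ and $g'$,
\[
 B_Y(g\circ g')\geq B_Y(g),\qquad \deg B_Y(g)\leq(k+1)\kappa^k.
\]
For $Y=\PP^k$, one has $\deg B_Y(g)=(k+1)(1-d^{-1})$.
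\end{proposition}

\begin{proof}
Let $Y_{ij}$ be the components of $(g')^{-1}(Y_i)$, and let $g_{ij}\colon\widetilde Y_{ij}\to\widetilde Y_i$ be the induced maps of normalizations.
The ramification divisor of $h_i\circ g_{ij}$ is at least $g_{ij}^*R_i$.
Its pushforward to $\PP^s$ is thus at least $\deg(g_{ij})\,h_{i*}R_i$.
Since $\sum_jw_{g'}(Y_{ij})=1$, the first inequality follows.

If $Y=\PP^k$, the ramification divisor has degree $(k+1)(d-1)$, and $g_*$ multiplies degrees of divisors by $d^{k-1}$.
This proves the last assertion. Assume from now on that $s<k$.

Choose a general line $\ell\subset\PP^s$, with $\ell=\PP^1$ if $s=1$.
By Bertini's theorem, $C:=\pi^{-1}(\ell)$ is an irreducible curve of degree $\kappa$, and $C_i:=h_i^{-1}(\ell)$ is a smooth irreducible curve, say of genus $\gamma_i$.
It is birational to its image $\overline C_i\subset\PP^k$.
These images are distinct, and $g^*[C]=\sum_ie_i[\overline C_i]$.
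The Riemann--Hurwitz formula for $C_i\to\ell$ and the equality $\sum_ie_i\deg h_i=\kappa d^k$ give
\begin{equation}\label{eq:RH}
 \deg B_Y(g)=2\kappa+2d^{-k}\sum_ie_i(\gamma_i-1).
\end{equation}

Since $C$ is cut out by forms of degree $\kappa$, there are such forms $Q_1,\ldots,Q_{k-1}$ vanishing on $C$ whose common zero set is a curve.
For general forms $Q'_j$ of degree $\kappa$, consider the schemes
\[
 \Gamma_t:=\{(Q_j+tQ'_j)\circ g=0\ \text{ for }1\leq j\leq k-1\}.
\]
Near $t=0$ they form a flat family of complete intersection curves.
The cycle of $\Gamma_0$ is at least $\sum_ie_i[\overline C_i]$.
The general member is smooth and connected, and its genus $\gamma$ satisfies
\[
 2\gamma=2+\bigl((k-1)\kappa d-k-1\bigr)(\kappa d)^{k-1}\leq(k-1)\kappa^kd^k .
\]

Apply semistable reduction \cite[Theorem~7.17]{KM}.
After a finite base change, the family is dominated by a family with the same general fiber whose central fiber $Z$ is a reduced connected nodal curve.
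The map $Z\to\PP^k$ pushes $[Z]$ forward to the cycle of $\Gamma_0$.
Hence the degrees of the components of $Z$ over $\overline C_i$ add up to at least $e_i$.
A component of degree $m$ over $\overline C_i$ has geometric genus at least $m(\gamma_i-1)$.
The geometric genera of all components of $Z$ add up to at most $\gamma$. Therefore
\[
 \sum_ie_i\max\{\gamma_i-1,0\}\leq\gamma .
\]
By \eqref{eq:RH}, we obtain $\deg B_Y(g)\leq2\kappa+(k-1)\kappa^k\leq(k+1)\kappa^k$.
\end{proof}

The next two degree bounds are standard.

\begin{lemma}\label{lem:degree}
\leavevmode
\begin{enumerate}
\item Let $B$ be an effective $\Q$-divisor on $\PP^s$ and let $\eps>0$ be rational. Some nonzero form of degree at most $s\deg B/\eps$ vanishes at every point $c$ with $\mult_cB\geq\eps$.
\item Some form of degree $\kappa-1$ vanishes on $Y\setminus Y^\circ$ but not identically on $Y$.
\end{enumerate}
\end{lemma}

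\begin{proof}
The multiplier ideal $\mathcal J=\mathcal J((s/\eps)B)$ vanishes at the points in (1).
By Nadel vanishing and Castelnuovo--Mumford regularity, $\mathcal J\otimes\mathcal O(\lfloor s\deg B/\eps\rfloor)$ is globally generated; see \cite[Propositions~9.3.2 and~9.4.26]{Laz}.
This proves (1).

For a general linear form $t$, the map $(\pi,t)\colon Y\to\PP^{s+1}$ is finite and birational onto a hypersurface $\{\Phi=0\}$ of degree $\kappa$.
Where $\partial\Phi/\partial t\neq0$, this hypersurface is smooth and \'etale over $\PP^s$, and $(\pi,t)$ is an isomorphism over that locus.
So $\partial\Phi/\partial t$ gives the form in (2).
\end{proof}

\subsection{Inverse branches over discs}

By purity of the branch locus, $h_i$ is \'etale over the complement of $\Supp h_{i*}R_i$.
Thus each $g\circ\iota_i$ is an unramified covering of degree $\deg(g|_{Y_i})$ over
\[
 Y^g:=Y^\circ\setminus\pi^{-1}(\Supp B_Y(g)).
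\]
The formula
\begin{equation}\label{eq:fiber}
 \Lambda_g\delta_b=\sum_i\frac{e_i}{d^k}\sum_{g(\iota_i(x))=b}\delta_{\iota_i(x)}
\end{equation}
holds for general $b\in Y$, and hence, by continuity, for all $b\in Y^g$.

\begin{definition}
Let $\Delta$ be a disc in a line $\ell\not\subset\Supp B_Y(g)$, and let $\beta\colon\Delta\to Y^\circ$ be a holomorphic section of $\pi$.
A \emph{sheet} over $\beta$ is a holomorphic map $\sigma\colon\Delta\to\widetilde Y_i$, for some $i$, with $g\circ\iota_i\circ\sigma=\beta$.
We put $w_\sigma:=e_i/d^k$ and $\bar\sigma:=\iota_i\circ\sigma$.
\end{definition}

\begin{lemma}\label{lem:sheets}
The sheets over $\beta$ satisfy:
\begin{enumerate}
\item $\sum_\sigma w_\sigma\delta_{\bar\sigma(t)}\leq\Lambda_g\delta_{\beta(t)}$ for every $t\in\Delta$;
\item $\sum_\sigma w_\sigma\geq1-2I(B_Y(g),\Delta)$;
\item $\sum_\sigma w_\sigma\int_\Delta\bar\sigma^*\omega\leq\kappa/d$.
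\end{enumerate}
\end{lemma}

\begin{proof}
Put $\Delta^*:=\Delta\setminus\Supp B_Y(g)$.
Distinct sheets in $\widetilde Y_i$ are disjoint over $\Delta^*$.
Thus (1) follows from \eqref{eq:fiber} on $\Delta^*$, and by continuity on $\Delta$.

Let $p\in\Delta\setminus\Delta^*$.
A small circle around $p$ in $\ell$ is freely homotopic, in the complement of $\Supp h_{i*}R_i$, to a circle in a nearby general line.
The latter line meets $\Supp h_{i*}R_i$ transversally at general points.
The monodromy of $h_i$ around such a point is a product of $m$ transpositions, where $m$ is the coefficient of the corresponding component in $h_{i*}R_i$.
Consequently, the monodromy around $p$ is a product of $(h_{i*}R_i\cdot\ell)_p$ transpositions.

It follows that $\pi_1(\Delta^*)$ fixes all but at most $2I(h_{i*}R_i,\Delta)$ points of a fiber of $h_i$.
Each fixed point gives a section of $h_i$ over $\Delta^*$, which extends to $\Delta$ because $h_i$ is finite.
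If the fixed point lies over $\beta(\Delta^*)$, this section is a sheet, since $\pi$ is locally injective on $Y^\circ$.
So $\widetilde Y_i$ contains at least $\deg(g|_{Y_i})-2I(h_{i*}R_i,\Delta)$ sheets.
Summing with weights $e_i/d^k$ proves (2).

The sheets in $\widetilde Y_i$ parametrize distinct branches of the curve $h_i^{-1}(\ell)$ injectively.
This curve has degree at most $d^{s-1}\deg Y_i$ with respect to $\iota_i^*\mathcal O(1)$.
Now (3) follows from \eqref{eq:degsum}.
\end{proof}

\section{Comparison of fibers and stratifications}\label{sec:strat}

We compare the fiber over a point of $Y$ with the average fiber over $Y$, first for one endomorphism and then along a tower.

\subsection{Estimates for a single endomorphism}

We keep Notation~\ref{not:Y}.

\begin{lemma}\label{lem:algtest}
Let $V\subset\PP^k$ be the common zero set of forms of degree $q$.
Then $(\Lambda_g\delta_b)(V)\geq(\Lambda_g\lambda_Y)(V)$ for every $b\in Y$. For $b\in Y^\circ$,
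\[
 (\Lambda_g\delta_b)(V)\leq(\Lambda_g\lambda_Y)(V)+2\mult_{\pi(b)}B_Y(g)+q\kappa/d .
\]
\end{lemma}

\begin{proof}
The function $b\mapsto(\Lambda_g\delta_b)(V)$ is upper semicontinuous.
At a general point of $Y$ it equals $\sum_{Y_i\subset V}w_g(Y_i)=(\Lambda_g\lambda_Y)(V)$.
This proves the first assertion.

Choose a form of degree $q$ whose zero set $Q$ contains $V$ but contains no $Y_i$ with $Y_i\not\subset V$.
Put $c:=\pi(b)$ and let $\ell$ be a general line through $c$.
Then $(B_Y(g)\cdot\ell)_c=\mult_cB_Y(g)$, and $\ell\not\subset h_i(\iota_i^{-1}(Q))$ whenever $Y_i\not\subset V$.
Take a disc $\Delta\subset\ell$ around $c$ so small that $I(B_Y(g),\Delta)=\mult_cB_Y(g)$ and that there is a section $\beta\colon\Delta\to Y^\circ$ with $\beta(c)=b$.

By Lemma~\ref{lem:sheets}, the measure $\Lambda_g\delta_b-\sum_\sigma w_\sigma\delta_{\bar\sigma(c)}$ is positive, of mass at most $2\mult_cB_Y(g)$.
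The sheets in components $Y_i\subset V$ have total weight at most $(\Lambda_g\lambda_Y)(V)$.
If $Y_i\not\subset V$, no component of $h_i^{-1}(\ell)$ lies in $\iota_i^{-1}(Q)$.
The number of sheets in $\widetilde Y_i$ with $\bar\sigma(c)\in Q$ is therefore bounded by the intersection number $q\,d^{s-1}\deg Y_i$.
By \eqref{eq:degsum}, all these sheets together have weight at most $q\kappa/d$.
\end{proof}

\begin{lemma}\label{lem:smoothtest}
Let $\beta\colon\mathbb B(c_0,3r)\to Y^\circ$ be a holomorphic section of $\pi$ over a ball in an affine chart of $\PP^s$.
There is a function $\eta(d)$, tending to zero as $d\to\infty$, such that
\[
 \bigl|\langle\Lambda_g(\delta_{\beta(c)}-\lambda_Y),\varphi\rangle\bigr|
 \leq4L(B_Y(g),c,r)+\eta(d)
\]
for every endomorphism $g$ of degree $d$, every $c\in\mathbb B(c_0,r)$, and every test function $\varphi$.
\end{lemma}

\begin{proof}
Put $\psi:=(P_g\varphi)|_Y$, so that $\psi$ is continuous and $|\psi|\leq1$.
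Constants denoted by $C$ do not depend on $g$, $c$ or $\varphi$.

Let $\Delta$ be a linear disc of center $c$ and radius $r$, not contained in $\Supp B_Y(g)$, and let $t\in\Delta$ satisfy $|t-c|<r/2$.
The area--diameter inequality \cite[Appendix]{BD} gives
\[
 \dist(\bar\sigma(c),\bar\sigma(t))^2\leq C\int_\Delta\bar\sigma^*\omega
\]
for every sheet $\sigma$ over $\beta|_\Delta$.
By Lemma~\ref{lem:sheets} and the Cauchy--Schwarz inequality,
\[
 |\psi(\beta(c))-\psi(\beta(t))|\leq4I(B_Y(g),\Delta)+Cd^{-1/2}.
\]
Averaging over $t\in\mathbb B(c,r/2)$, we get
\[
 |\psi(\beta(c))-\langle\lambda_Y,\psi\rangle|
 \leq4L(B_Y(g),c,r)+Cd^{-1/2}
 +C\|\psi-\langle\lambda_Y,\psi\rangle\|_{L^1(\lambda_Y)} .
\]

It remains to show that the last norm tends to zero as $d\to\infty$, uniformly in $g$ and $\varphi$.
By \eqref{eq:fiber}, locally on $Y^g$ the function $\psi$ is a convex combination of the compositions of $\varphi$ with inverse branches.
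Convexity and \eqref{eq:degsum} give
\[
 \int_{Y^g}i\partial\psi\wedge\bar\partial\psi\wedge\omega^{s-1}
 \leq C\sum_i\frac{e_i}{d^k}\int_{Y_i}\omega\wedge(g^*\omega)^{s-1}
 =\frac{C\kappa}{d}.
\]
The set $Y^\circ\setminus Y^g$ is a proper analytic subset and $\psi$ is bounded.
Hence $\psi\in W^{1,2}_{\mathrm{loc}}(Y^\circ)$, with the same gradient bound.
The manifold $Y^\circ$ is connected.
By Rellich's theorem, every sequence of such functions with $d\to\infty$ has a subsequence converging in $L^2_{\mathrm{loc}}(Y^\circ)$ to a constant.
Since $|\psi|\leq1$, it converges in $L^1(\lambda_Y)$, as required.
\end{proof}

\subsection{Stratifications of bounded degree}

\begin{definition}
A sequence of functions $(\varphi_n)$ on $\PP^k$ is \emph{admissible} in either of the following cases:
\begin{itemize}
\item every $\varphi_n$ is a test function;
\item there is an integer $q$ such that every $\varphi_n$ is the indicator function of a common zero set, possibly empty, of forms of degree $q$.
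\end{itemize}
For a sequence $\nu_\bullet=(\nu_n)_{n\gg0}$ of signed measures of bounded total variation, set
\[
 \|\nu_\bullet\|:=\sup_{(\varphi_n)\text{ admissible}}\ \limsup_{n\to\infty}|\langle\nu_n,\varphi_n\rangle| .
\]
This is a seminorm, and $\|\nu_\bullet\|=0$ implies that $\nu_n\to0$ weakly.
Given a tower, we write $\Lambda_{l,\bullet}\nu$ for the sequence $(\Lambda_{l,n}\nu)_{n>l}$.
\end{definition}

\begin{lemma}\label{lem:flat}
Let $\ff$ be a tower, $l\geq0$, and $\eps>0$.
Every subvariety $Y$ has a proper algebraic subset $Y^\flat$, of total degree bounded in terms of $k$, $\eps$ and $\deg Y$ only, with the following property.
For every probability measure $\lambda$ on $Y$ with $\lambda(Y^\flat)=0$,
\begin{equation}\label{eq:flat}
 \|\Lambda_{l,\bullet}(\lambda-\lambda_Y)\|\leq\eps .
\end{equation}
In particular, $\|\Lambda_{l,\bullet}(\lambda-\lambda_Y)\|=0$ if $\lambda$ is diffuse on $Y$.
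\end{lemma}

\begin{proof}
If $Y$ is a point, take $Y^\flat=\varnothing$.
Otherwise, we may assume that $\eps$ is rational, and we put $\eps':=\eps/12$ and $B_n:=B_Y(F_{l,n})$.
By Proposition~\ref{prop:RH}, the $B_n$ increase and have degree at most $(k+1)(\deg Y)^k$.
Choose $n_0$ such that $\deg(B_n-B_{n_0})\leq\eps'$ for all $n\geq n_0$.
Lemma~\ref{lem:degree} gives a form, not identically zero on $Y$, whose zero set $Y^\flat$ in $Y$ contains
\[
 (Y\setminus Y^\circ)\cup\{b\in Y\mid\mult_{\pi(b)}B_{n_0}\geq\eps'\}.
\]
The degree of this form is bounded in terms of $k$, $\eps$ and $\deg Y$, independently of $n_0$.
B\'ezout's theorem then bounds the total degree of $Y^\flat$.

Let $b\in Y\setminus Y^\flat$ and $c:=\pi(b)$.
For a small $r>0$, the map $\pi$ has a section through $b$ over $\mathbb B(c,3r)$ with values in $Y^\circ$, and $L(B_{n_0},c,r)\leq2\eps'$. Hence
\[
 \mult_cB_n\leq L(B_n,c,r)\leq3\eps'\qquad(n\geq n_0).
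\]
Since $D_{l,n}\to\infty$, Lemmas~\ref{lem:algtest} and~\ref{lem:smoothtest} prove \eqref{eq:flat} for $\lambda=\delta_b$.
For a general $\lambda$, fix an admissible sequence, integrate with respect to $b$, and apply Fatou's lemma for upper limits of uniformly bounded functions.
The last assertion follows because $\eps$ is arbitrary.
\end{proof}

\begin{proposition}\label{prop:strat}
For every $\eps>0$ there is a constant $C(k,\eps)$ with the following property.
For every tower and every $l\geq0$, there is a finite family $\mathscr S_l(\eps)$ of subvarieties, of total degree at most $C(k,\eps)$, such that each subvariety $Y$ is contained in some $Z\in\mathscr S_l(\eps)$ satisfying
\begin{equation}\label{eq:strat}
 \|\Lambda_{l,\bullet}(\lambda_Y-\lambda_Z)\|\leq\eps .
\end{equation}
\end{proposition}

\begin{proof}
Start with $\PP^k$, and whenever a subvariety $Z$ has been included, include the components of $Z^\flat$ as well.
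Dimensions drop at each step, so the construction ends after at most $k$ steps.
By Lemma~\ref{lem:flat}, the total degree is bounded in terms of $k$ and $\eps$.
Given $Y$, take a minimal member $Z$ containing it.
Then $Y\not\subset Z^\flat$, so $\lambda_Y(Z^\flat)=0$, and \eqref{eq:flat} applies.
\end{proof}

\section{Persistent chains and the proof of the main theorem}\label{sec:chains}

Fix a tower $\ff$.
We apply Proposition~\ref{prop:strat} with $\eps$ fixed and $l$ large.

\subsection{Finiteness and decomposition}

For a chain $W$, the weights $w_{F_{l,n}}(W_n)$ are non-increasing in $n$. Denote their limit by $w_l(W)$.
By \eqref{eq:weight},
\begin{equation}\label{eq:persistent}
 W\text{ is persistent}\iff w_0(W)>0\ \text{ and }\ \liminf_{n\to\infty}\deg W_n<\infty .
\end{equation}
If $w_0(W)>0$, multiplicativity gives
\begin{equation}\label{eq:wl}
 w_l(W)=\frac{w_0(W)}{w_{F_l}(W_l)}\longrightarrow1\qquad(l\to\infty).
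\end{equation}

\begin{proposition}\label{prop:finite}
Put $N(k):=C(k,1/4)$.
There are at most $N(k)$ persistent chains, and $\sum_W\deg W_l\leq N(k)$ for all large $l$.
\end{proposition}

\begin{proof}
Let $W$ be persistent, and let $l$ be so large that $w_l(W)>1/2$.
We claim that $W_l\in\mathscr S_l(1/4)$.
Take $Z\supset W_l$ as in Proposition~\ref{prop:strat}, and suppose that $Z\neq W_l$.
Then $\dim Z>\dim W$, and \eqref{eq:diffuse} gives
\[
 (\Lambda_{l,n}\lambda_Z)(W_n)=0,\qquad
 (\Lambda_{l,n}\lambda_{W_l})(W_n)=w_{F_{l,n}}(W_n)>1/2 .
\]
Choose $q$ such that $\deg W_n\leq q$ for infinitely many $n$.
Let $\varphi_n$ be the indicator function of $W_n$ for these $n$, and zero for the others.
This admissible sequence contradicts \eqref{eq:strat}, and the claim follows.

Two distinct chains differ at all large indices.
Thus any finite set of persistent chains gives, for all large $l$, distinct members of $\mathscr S_l(1/4)$.
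Both assertions follow.
\end{proof}

\begin{theorem}\label{thm:decomp}
Let $m\geq0$ and let $Y$ be a subvariety.
There are numbers $c_W\geq0$ of sum one, indexed by the persistent chains with $Y\subset W_m$, such that
\[
 \Bigl\|\Lambda_{m,\bullet}\lambda_Y-\sum_Wc_W\,\mu_{\bullet,W}\Bigr\|=0 .
\]
\end{theorem}

\begin{proof}
We use descending induction on $\dim Y$, simultaneously for all $m$.
Let $\mathscr K$ be the set of convex combinations allowed in the statement.
It is nonempty because of the trivial chain, and it is parametrized by a compact simplex by Proposition~\ref{prop:finite}.
For a sequence $\nu_\bullet$ of probability measures, let $\rho(\nu_\bullet)$ be its distance to $\mathscr K$ in the seminorm $\|\cdot\|$.
This distance is attained, and $\rho$ is convex and at most $2$.
Fix $0<\eps<1$ and put $C:=C(k,\eps)$.
It suffices to prove that $\rho(\Lambda_{m,\bullet}\lambda_Y)\leq3\eps$.

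The components $Y'$ of $F_{m,l}^{-1}(Y)$, for $l\geq m$, are the vertices of a rooted tree.
The weight $w(Y'):=w_{F_{m,l}}(Y')$ of a vertex is the sum of the weights of its children.
Call a vertex \emph{heavy} if its weight is at least $\eps/C$.
The heavy vertices form a subtree.
Since pairwise incomparable vertices have total weight at most one, this subtree is a union of at most $C/\eps$ finite or infinite paths.
An infinite path determines a chain $W$ with $W_m=Y$ and $w_0(W)>0$.
By \eqref{eq:persistent}, either $W$ is persistent or $\deg W_l\to\infty$.
In view of \eqref{eq:wl}, we can therefore fix $l$ with the following property:
\begin{itemize}
\item[$(*)$] every heavy component of $F_{m,l}^{-1}(Y)$ of degree at most $C$ equals $W_l$ for a persistent chain $W$ with $W_m=Y$ and $w_l(W)\geq1-\eps/2$.
\end{itemize}

By \eqref{eq:diffuse}, the last assertion of Lemma~\ref{lem:flat}, and convexity,
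\begin{equation}\label{eq:convex}
 \rho(\Lambda_{m,\bullet}\lambda_Y)\leq\sum_{Y'}w(Y')\,\rho(\Lambda_{l,\bullet}\lambda_{Y'}),
\end{equation}
where $Y'$ runs over the components of $F_{m,l}^{-1}(Y)$.
There are three cases.

\emph{Case 1: $Y'\notin\mathscr S_l(\eps)$.}
Proposition~\ref{prop:strat} gives $Z\supsetneq Y'$ with $\|\Lambda_{l,\bullet}(\lambda_{Y'}-\lambda_Z)\|\leq\eps$.
The induction hypothesis applies to $l$ and $Z$.
Every chain with $Z\subset W_l$ satisfies $Y\subset W_m$, so $\rho(\Lambda_{l,\bullet}\lambda_Z)=0$.
Hence $\rho(\Lambda_{l,\bullet}\lambda_{Y'})\leq\eps$.
This case does not occur when $Y=\PP^k$.

\emph{Case 2: $Y'\in\mathscr S_l(\eps)$ and $Y'$ is heavy.}
Then $\deg Y'\leq C$, so $Y'=W_l$ for a chain as in $(*)$.
The measure $\mu_{l,W}$ is diffuse on $Y'$, and \eqref{eq:diffuse} gives
\[
 \Lambda_{l,n}\mu_{l,W}\geq w_{F_{l,n}}(W_n)\,\mu_{n,W}\geq(1-\eps/2)\,\mu_{n,W}.
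\]
Thus $\Lambda_{l,n}\mu_{l,W}-\mu_{n,W}$ has total variation at most $\eps$.
By Lemma~\ref{lem:flat}, we again have $\rho(\Lambda_{l,\bullet}\lambda_{Y'})\leq\eps$.

\emph{Case 3: $Y'\in\mathscr S_l(\eps)$ and $Y'$ is not heavy.}
There are at most $C$ such components, so their total weight is at most $\eps$.

The first two cases together contribute at most $\eps$ to \eqref{eq:convex}, and the third contributes at most $2\eps$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) is Proposition~\ref{prop:finite}, and part (2) is Theorem~\ref{thm:decomp} with $m=0$ and $Y=\{a\}$.
If $a\notin E(\ff)$, only the trivial chain occurs, so
\begin{equation}\label{eq:strongequi}
 \|\Lambda_{0,\bullet}(\delta_a-\omega^k)\|=0 .
\end{equation}
Since $\Lambda_{0,n}\omega^k$ gives no mass to hypersurfaces, this proves one implication in (3).
Conversely, let $a\in W_0$ for a nontrivial persistent chain $W$. Then
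\begin{equation}\label{eq:concentration}
 (\Lambda_{0,n}\delta_a)(W_n)\geq w_{F_n}(W_n)\geq w_0(W)>0 .
\end{equation}
Here we use the first assertion of Lemma~\ref{lem:algtest} if $\dim W>0$, and the definition of the weight if $\dim W=0$.
By (1), the $W_n$ lie in hypersurfaces of bounded degree.
\end{proof}

\subsection{Bounded, random and forward compositions}

For a bounded tower, we can choose homogeneous lifts $\widetilde f_n$ to $\C^{k+1}$ and a constant $C$ such that $|\log\|\widetilde f_n\||\leq C$ on the unit sphere for all $n$.
Since $\sum_{j=m}^{n-1}D_{m,j}\leq D_{m,n}$, their compositions satisfy
\begin{equation}\label{eq:lifts}
 \bigl|\log\|\widetilde F_{m,n}(z)\|\bigr|\leq CD_{m,n}\qquad(\|z\|=1).
\end{equation}
In particular,
\begin{equation}\label{eq:potentials}
 D_n^{-1}F_n^*\omega=\omega+dd^cu_n\quad\text{with}\quad|u_n|\leq C .
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
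The first assertion follows from \eqref{eq:strongequi}.

(1) Let $a\in W_0$ with $W$ nontrivial and persistent.
Choose forms $h_n$ of a fixed degree, vanishing on $W_n$, with $\sup|h_n|=1$.
Along a subsequence, $h_n\to h\neq0$, $\Lambda_{0,n}\delta_a\to\nu$, and $\Lambda_{0,n}\omega^k\to\nu'$.
By \eqref{eq:concentration}, we have $\nu(\{h=0\})>0$.
By \eqref{eq:potentials} and the Chern--Levine--Nirenberg inequality, the integrals of $-\log|h|$ against $\Lambda_{0,n}\omega^k=(\omega+dd^cu_n)^k$ are bounded.
Hence $\nu'(\{h=0\})=0$, and $\nu\neq\nu'$.

(2) For $\eps>0$, let $\mathscr A_\eps$ be the set of towers having a persistent chain with $w_{f_1}(W_1)<1-\eps$ or $\deg W_0>N(k)$.
Parametrizing subvarieties by Chow varieties, we see that $\mathscr A_\eps$ is the projection of a Borel set, and so is universally measurable.
The persistent chains of the shifted tower $(f_{l+1},f_{l+2},\ldots)$ are exactly the tails of those of $\ff$.
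By Proposition~\ref{prop:finite} and \eqref{eq:wl}, this shifted tower lies outside $\mathscr A_\eps$ for all large $l$.
Stationarity then forces $\mathscr A_\eps$ to have probability zero.
So, almost surely, every persistent chain has $\deg W_{n-1}\leq N(k)$ and $w_{f_n}(W_n)=1$ for all $n$.
The last equality means that $f_n^{-1}(W_{n-1})=W_n$.
\end{proof}

Now let $(g_n)_{n\geq1}$ be a bounded sequence of endomorphisms of degree at least two, and put $G_n:=g_n\circ\cdots\circ g_1$.
The measures $\Lambda_{G_n}\omega^k$ converge to the equilibrium measure $\mu$ of the sequence; see \cite{FW} and \cite[Section~3]{Peters}.
Given points $a_n$, we call $(\ff,a)$ a \emph{limit pair} if there are integers $n_j\to\infty$ with $a_{n_j}\to a$ and $g_{n_j+1-i}\to f_i$ for every $i\geq1$.

\begin{theorem}\label{thm:forward}
If $a\notin E(\ff)$ for every limit pair $(\ff,a)$, then $\Lambda_{G_n}\delta_{a_n}\to\mu$.
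\end{theorem}

\begin{proof}
By compactness, it is enough to prove convergence along a sequence $(n_j)$ defining a limit pair $(\ff,a)$.
Let $F^j_{m,n}$ denote the compositions formed from the maps $f^j_i:=g_{n_j+1-i}$.
Then $F^j_{l,n_j}=G_{n_j-l}$, and $F^j_{m,n}\to F_{m,n}$ for fixed $m,n$.
Write $B:=B_{\PP^k}$.

Fix a rational $\eps>0$ and an integer $p\geq1$ with $(k+1)2^{-p}\leq\eps$.
By Lemma~\ref{lem:degree}, the points where $B(F_{l,l+p})$ has multiplicity at least $\eps$ lie in a hypersurface $V_l$ whose degree is bounded independently of $l$.
By Theorem~\ref{thm:main}(3), we can fix $l$ with $(\Lambda_{0,l}\delta_a)(V_l)\leq\eps$.

Let $b\in F_l^{-1}(a)\setminus V_l$, and choose $r>0$ with $L(B(F_{l,l+p}),b,2r)<\eps$.
The Jacobians of the maps $F^j_{l,l+p}$ converge, so $B(F^j_{l,l+p})\to B(F_{l,l+p})$ as currents.
Hence there is a neighborhood $U_b\subset\mathbb B(b,r)$ of $b$ such that
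\[
 L(B(F^j_{l,l+p}),b',r)\leq2\eps
\]
for all $b'\in U_b$ and all large $j$.
By Proposition~\ref{prop:RH}, the divisor $B(G_{n_j-l})-B(F^j_{l,l+p})$ is effective, of degree at most $\eps$.
For a test function $\varphi$, Lemma~\ref{lem:smoothtest} now gives
\[
 \limsup_{j\to\infty}\ \sup_{b'\in U_b}
 \bigl|\langle\Lambda_{G_{n_j-l}}\delta_{b'}-\mu,\varphi\rangle\bigr|\leq12\eps .
\]
The measures $\Lambda_{F^j_{0,l}}\delta_{a_{n_j}}$ converge to $\Lambda_{0,l}\delta_a$.
So the lower limit of their masses on the union of the finitely many $U_b$ is at least $1-\eps$.
Integrating with respect to these measures, we obtain
\[
 \limsup_{j\to\infty}\bigl|\langle\Lambda_{G_{n_j}}\delta_{a_{n_j}}-\mu,\varphi\rangle\bigr|\leq14\eps .
 \qedhere
\]
\end{proof}

\begin{remark}
\leavevmode
\begin{enumerate}
\item Let $f_1$ be arbitrary and let $f_n=[z_0^2:\cdots:z_k^2]$ for $n\geq2$.
The persistent chains correspond to the coordinate subspaces, and $E(\ff)$ is the image under $f_1$ of the union of the coordinate hyperplanes.
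Thus the degree of $E(\ff)$, unlike its number of components, is not bounded in terms of $k$ when $k\geq2$.
\item For $f_n(z)=z^{2^n}+z^{-1}$ on $\PP^1$, the constant chain $\{\infty\}$ is persistent, although no $f_n$ is totally ramified at $\infty$.
\item The assumption that the $F_n$ are successive compositions cannot be dropped.
Suppose that $(a_n)$ takes each value in a countable dense subset of $\C$ infinitely often.
For the maps $z^{2^n}+a_n$, every point of this subset violates \eqref{eq:equi}.
\end{enumerate}
\end{remark}

\section{Pullbacks of positive closed $(1,1)$-currents}\label{sec:currents}

This section contains the proof of Theorem~\ref{thm:currents}.
We first bound the multiplicities of pulled-back divisors, and then combine this bound with a volume estimate.

\subsection{Multiplicities of pulled-back divisors}

\begin{lemma}\label{lem:conical}
Every conical chain is persistent.
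\end{lemma}

\begin{proof}
Put $p:=\codim W$ and $o_n:=\ord_{W_n}(F_n^*\mathcal I_{W_0})$.
At the generic point of $W_0$, the ideal $\mathcal I_{W_0}$ has $p$ generators.
Their pullbacks form a system of parameters of the regular local ring at the generic point of $W_n$, and each has order at least $o_n$.
The ideal they generate has colength $e_{F_n}(W_n)$, so $e_{F_n}(W_n)\geq o_n^{\,p}$.
\end{proof}

We use real valuations of $\C(\PP^k)$ that are trivial on $\C$, with the topology of pointwise convergence.
Evaluation on a divisor is continuous.
We need three properties of the log discrepancy $A$.
\begin{itemize}
\item It is homogeneous and lower semicontinuous \cite[Section~5]{JM}.
\item If $v$ is nontrivial with center $Z$, then $v(\mathfrak a)\leq A(v)\ord_Z(\mathfrak a)$ for every nonzero ideal $\mathfrak a$ \cite[Proposition~5.10]{JM}.
\item If $v$ is divisorial and $g$ has ramification divisor $R_g$, then $A(g_*v)=A(v)+v(R_g)$; see \cite[Proposition~5.20]{KM} or \cite[Lemma~3.2]{Yoshikawa}.
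\end{itemize}
Limits of long orbit segments of valuations with bounded log discrepancy, as in the next proof, are used for a single polarized endomorphism in \cite[Proposition~8.3]{Yoshikawa}.

\begin{proposition}\label{prop:mult}
Let $\ff$ be any tower, and let $H$ be an effective divisor whose support contains $W_0$ for no conical chain $W$. Then
\[
 D_n^{-1}\max_{x\in\PP^k}\mult_x(F_n^*H)\longrightarrow0 .
\]
\end{proposition}

\begin{proof}
Suppose that $\mult_{x_n}(F_n^*H)\geq cD_n$ for some $c>0$ and for all $n$ in an infinite set $J$.
For $n\in J$ and $j\leq n$, put
\[
 v_{j,n}:=D_{j,n}^{-1}\,(F_{j,n})_*\ord_{x_n}.
\]
The multiplicity of an effective divisor at a point is at most its degree.
Hence $0\leq v_{j,n}(Q)\leq\deg Q$ for every effective divisor $Q$, and
\[
 A(v_{j,n})=\frac{k+\mult_{x_n}R_{F_{j,n}}}{D_{j,n}}\leq k+1 .
\]
In particular, the values of the $v_{j,n}$ on each nonzero rational function are bounded.
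Taking limits along one nonprincipal ultrafilter on $J$, we obtain real valuations $v_j$ such that
\[
 (f_j)_*v_j=d_jv_{j-1},\qquad A(v_j)\leq k+1,\qquad v_0(H)\geq c .
\]
They are nontrivial, and their centers $W_j$ form a nontrivial chain with $W_0\subset\Supp H$. Moreover,
\[
 (k+1)\ord_{W_j}(F_j^*\mathcal I_{W_0})\geq v_j(F_j^*\mathcal I_{W_0})=D_j\,v_0(\mathcal I_{W_0}).
\]
Since $v_0(\mathcal I_{W_0})>0$, this chain is conical, contrary to the assumption on $H$.
\end{proof}

\subsection{Volume estimates and the Lelong number criterion}

For iterates, estimates of the following kind are standard; see \cite{FS,FJ03,Guedj}.

\begin{lemma}\label{lem:volume}
For a bounded tower there is a constant $C_0$ such that
\[
 \Vol(F_{m,n}(U))\geq\exp\bigl(-C_0D_{m,n}/\Vol(U)\bigr)
\]
for all $m<n$ and every Borel set $U$ of positive volume.
\end{lemma}

\begin{proof}
Write $F:=F_{m,n}$, $D:=D_{m,n}$, and $F^*\omega^k=J_F\,\omega^k$.
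Let $h$ be the Jacobian determinant of the lift $\widetilde F$ in \eqref{eq:lifts}. It is a form of degree $(k+1)(D-1)$.
On the unit sphere,
\[
 J_F=D^{-2}\,|h|^2\,\|\widetilde F\|^{-2(k+1)} .
\]
Constants denoted by $C$ are independent of $m$ and $n$.
By \eqref{eq:lifts} and Cauchy's inequalities, $\sup|h|\leq e^{CD}$.
Since $\int J_F\,\omega^k=D^k$, we also have $\sup|h|\geq e^{-CD}$.
The $\omega$-plurisubharmonic functions with supremum zero form a compact subset of $L^1$.
Applied to $(\deg h)^{-1}\log(|h|/\sup|h|)$, this gives $\|\log J_F\|_{L^1}\leq CD$.
By Jensen's inequality,
\[
 \Vol(F(U))\geq D^{-k}\int_UJ_F\,\omega^k
 \geq D^{-k}\Vol(U)\exp\bigl(-CD/\Vol(U)\bigr).
\]
The first two factors are absorbed by increasing the constant.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:currents}]
Write $S=\omega+dd^cu$, where $u\leq0$ is $\omega$-plurisubharmonic.

\emph{Necessity.}
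Suppose that $S$ has generic Lelong number $c>0$ along $W_0$ for a conical chain $W$.
Then $u\leq c\log\dist(\cdot,W_0)+O(1)$.
Near a smooth point of $W_0$, this distance is comparable to the largest modulus of local generators of $\mathcal I_{W_0}$.
So the Lelong number of $F_n^*S$ at a general point of $W_n$ is at least $c\ord_{W_n}(F_n^*\mathcal I_{W_0})$.
By upper semicontinuity of Lelong numbers, a subsequence of $D_n^{-1}F_n^*S$ converges to a current with a positive Lelong number at some point.
By \eqref{eq:potentials}, every limit of $D_n^{-1}F_n^*\omega$ has bounded potentials.
Hence $D_n^{-1}F_n^*(S-\omega)$ does not tend to zero.

\emph{Sufficiency.}
Assume that all the generic Lelong numbers in the statement vanish.
We show that $D_n^{-1}u\circ F_n\to0$ in measure.
By \eqref{eq:potentials}, the functions $D_n^{-1}u\circ F_n+u_n$ are $\omega$-plurisubharmonic and uniformly bounded above, so compactness will then give convergence in $L^1$.

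Suppose that, for some $\tau>0$ and infinitely many $n$, the set
\[
 U_n:=\{u\circ F_n<-2\tau D_n\}
\]
has volume at least $\tau$.
Put $M:=2C_0/\tau$ and choose $q>M/\tau$.

Let $\mathcal J$ be the sheaf of holomorphic germs $h$ such that $|h|^2e^{-qu}$ is locally integrable.
It is coherent by Nadel's theorem.
By Skoda's theorem, $e^{-2\phi}$ is integrable near any point where the plurisubharmonic function $\phi$ has Lelong number less than one; see \cite[Lemma~5.6 and Proposition~5.7]{Demailly} for both results.
Thus the zero set of $\mathcal J$ contains $W_0$ for no conical chain $W$.
There are only finitely many such chains, and a high twist of $\mathcal J$ is globally generated.
Hence there is a nonzero form $h$, vanishing identically on none of these $W_0$, with
\begin{equation}\label{eq:int1}
 \int|h|^2e^{-qu}\,\omega^k<\infty .
\end{equation}
By Proposition~\ref{prop:mult}, we can fix $l$ such that $F_l^*\operatorname{div}(h)$ has multiplicity less than $D_l$ at every point.
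Skoda's theorem gives
\begin{equation}\label{eq:int2}
 \int(|h|\circ F_l)^{-2/D_l}\,\omega^k<\infty .
\end{equation}

For $n>l$, let $U_n'$ be the part of $U_n$ where $|h|^2\circ F_n\geq e^{-q\tau D_n}$, and put $U_n'':=U_n\setminus U_n'$.
The integrand of \eqref{eq:int1} is at least $e^{q\tau D_n}$ on $F_n(U_n')$.
The integrand of \eqref{eq:int2} is at least $e^{q\tau D_{l,n}}$ on $F_{l,n}(U_n'')$.
Therefore, with $C$ independent of $n$,
\[
 \Vol(F_n(U_n'))\leq Ce^{-q\tau D_n},\qquad
 \Vol(F_{l,n}(U_n''))\leq Ce^{-q\tau D_{l,n}} .
\]
For infinitely many $n$, one of $U_n'$ and $U_n''$ has volume at least $\tau/2$.
For these $n$, Lemma~\ref{lem:volume} gives
\[
 \Vol(F_n(U_n'))\geq e^{-MD_n}\quad\text{or}\quad
 \Vol(F_{l,n}(U_n''))\geq e^{-MD_{l,n}} .
\]
Since $q\tau>M$, both alternatives fail for large $n$. This contradiction completes the proof.
\end{proof}

\end{document}
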